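\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,esint,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bs}{\backslash}
\newcommand{\af}{\mathfrak a}
\newcommand{\gf}{\mathfrak g}
\newcommand{\kf}{\mathfrak k}
\newcommand{\pf}{\mathfrak p}
\newcommand{\cM}{\mathcal M}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Uniform quantum ergodicity in higher rank]{Quantum ergodicity in higher rank, uniformly in the lattice and the spectral parameter}
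\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the quantum variance of Maass forms on compact locally symmetric spaces of rank $r\ge2$, uniformly in the lattice and in the spectral parameter. For quotients of $\SL_d(\R)/\SO(d)$, $d\ge3$, quantum ergodicity follows whenever the volume or the spectral parameter tends to infinity, with no further hypothesis. On congruence covers the variance decays like the $r$-th power of the logarithm.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Y$ be a closed Riemannian manifold with an orthonormal basis $\{\psi_j\}$ of Laplace eigenfunctions. The \emph{quantum variance} of a function $a$ on $Y$ is the mean of
\[
\Big|\langle a\psi_j,\psi_j\rangle-\fint_Y a\Big|^2
\]
over the eigenfunctions in some spectral window, where $\fint$ denotes an average. \v{S}nirel'man \cite{Sn}, Zelditch \cite{Z1} and Colin de Verdi\`ere \cite{CdV} proved that if the geodesic flow is ergodic and $a$ is continuous, then the variance over the eigenvalues up to $\lambda$ tends to zero as $\lambda\to\infty$. In negative curvature it is $O(1/\log\lambda)$ for smooth $a$ \cite{Z2}. Anantharaman and Le Masson \cite{AL} introduced a second limit, in which the window is fixed and the space grows.

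In this paper we prove a single inequality which governs both limits, and every mixture of the two, for locally symmetric spaces of higher rank.

\subsection{Locally symmetric spaces of higher rank}
Let $G=\prod_iG_i$ be a finite product of connected non-compact simple Lie groups with trivial center, and assume that $G$ has real rank $r\ge2$. Let $K$ be a maximal compact subgroup and $S=G/K$. For an irreducible cocompact lattice $\Gamma\subset G$, possibly with torsion, put
\[
X=\Gamma\bs G,\qquad Y=\Gamma\bs S,\qquad V=\vol(X)=\vol(Y).
\]
Let $\{\psi_j\}$ be any orthonormal basis of $L^2(Y)$ consisting of Maass forms, that is, of joint eigenfunctions of the invariant differential operators. The form $\psi_j$ has a spectral parameter $\nu_j\in\af_\C^*$, defined up to the Weyl group $W$. We write $\nu_j\in\Omega$ if some $W$-translate of $\nu_j$ lies in $\Omega$, and we let $N(\Omega,\Gamma)$ be the number of such $j$. Our windows are the tempered balls
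\[
B_0(\nu,\varrho)=\{\lambda\in i\af^*:\|\lambda-\nu\|\le\varrho\},\qquad \nu\in i\af^*.
\]

Quantum ergodicity in a fixed window was established for Benjamini--Schramm convergent sequences of rank one in \cite{LS,ABL}. Brumley and Matz \cite[Theorem 1.1]{BM} took up the higher rank problem. Their theorem concerns uniformly discrete torsion free lattices in $\SL_d(\R)$ of growing covolume, a fixed sufficiently regular $\nu$, and a fixed sufficiently large $\varrho$. Peterson found an error in one of their volume estimates, and treated a $p$-adic analogue \cite{Pe}. Brumley, Marshall, Matz and Peterson \cite{BMMP} have since repaired the argument and extended it to groups having a factor of type $A_n$, $B_n$, $C_n$, $D_n$ or $E_7$. Theirs is the closest result to ours. The lattices in it are again uniformly discrete and torsion free, and the window is a fixed compact set avoiding certain hyperplanes.

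Less is known when $Y$ is fixed and $\nu\to\infty$. The geodesic flow is not ergodic in higher rank, and the introduction of \cite{BM} records the analogue of \v{S}nirel'man's theorem as an open problem. Silberman and Venkatesh \cite{SV} constructed microlocal lifts in this setting, and Kelmer \cite{Ke} treated products of hyperbolic planes. Lutsko \cite{Lu} has announced work in progress on a fixed compact quotient.

\subsection{Main results}
Two invariants of $\Gamma$ enter our estimate. Let $Y_{\le L}$ be the set of points at which the injectivity radius $\frac12\min_{\gamma\ne1}d(x,\gamma x)$ is at most $L$, and put
\[
\omega(\Gamma)=\sup\{L\ge0:\vol(Y_{\le L})\le e^{-L}V\}.
\]
Benjamini--Schramm convergence to $S$ means exactly that $\omega\to\infty$. Next, let $q(\Gamma)$ be the integrability exponent of $L^2_0(X)$: the infimum of those $p$ for which a dense subspace has all its matrix coefficients in $L^p(G)$. It is always finite \cite{KS}. It is bounded in terms of $G$ alone when $G$ has property (T) \cite{Co}, and it is bounded along the congruence subgroups of a fixed lattice \cite{Cl}.

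We write $\varphi_\lambda$ for the spherical function with parameter $\lambda$.

\begin{theorem}\label{thm:main}
Let $q,\varrho_0\ge1$. There is a constant $C_0=C_0(G,q,\varrho_0)$ with the following property. Let $\Gamma\subset G$ be an irreducible cocompact lattice with $q(\Gamma)\le q$, let $\nu\in i\af^*$, and put
\[
T=\omega(\Gamma)+\log(2+\|\nu\|).
\]
If $C_0/T\le\varrho\le\varrho_0$, then $N=N(B_0(\nu,\varrho),\Gamma)$ is positive, and for all $a\in L^\infty(X)$ and all $h\in G$,
\begin{equation}\label{eq:main}
\frac1N\sum_{\nu_j\in B_0(\nu,\varrho)}\bigg|\int_Xa(x)\psi_j(xh)\overline{\psi_j(x)}\,dx-\varphi_{\nu_j}(h)\fint_Xa\bigg|^2\le\frac{C_0\|a\|_\infty^2}{T^{r}}.
\end{equation}
\end{theorem}

For $h=1$ and $a\in L^\infty(Y)$, the left side is the quantum variance. The parameter $\nu$ may be arbitrarily large and may lie on any wall, and no regularity is asked of $a$. In the setting of \cite{BM}, where we take $G=\mathrm{PSL}_d(\R)$, all auxiliary hypotheses disappear.

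\begin{corollary}\label{cor:T}
Suppose that $G$ has property {\rm(T)}, as it does when $G$ is simple. Fix $\varrho>0$. Let $\Gamma_n$ be any irreducible cocompact lattices and $\nu^{(n)}\in i\af^*$ any parameters such that
\[
\vol(Y_n)+\|\nu^{(n)}\|\longrightarrow\infty .
\]
Then the left side of \eqref{eq:main}, formed with $\Gamma_n$ and $B_0(\nu^{(n)},\varrho)$, tends to zero, uniformly over $\|a\|_\infty\le1$ and $h\in G$.

If the $\Gamma_n$ are congruence subgroups of a fixed lattice, then property {\rm(T)} is not needed, and the left side is $O\big(\log^{-r}(\vol(Y_n)+\|\nu^{(n)}\|)\big)$.
\end{corollary}

Since \eqref{eq:main} is uniform in $h$, it can be integrated over $h$. Taking $h$ bounded gives integral operators of finite propagation, which together with shrinking windows were left open in \cite[\S1.2]{BM}. Taking $h$ at distance about $1/\|\nu\|$ from the identity gives pseudo-differential operators. To state this, let $\gf=\pf\oplus\kf$ be the Cartan decomposition, and view a symbol $\mathsf a\in C_c^\infty(T^*Y)$ as a $K$-invariant function on $X\times\pf^*$. Its quantization in geodesic coordinates is
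\[
\Op_\hbar(\mathsf a)\psi(x)=\int_\pf\check{\mathsf a}(x,P)\psi(xe^{\hbar P})\,dP,\qquad\text{where}\quad \mathsf a(x,\xi)=\int_\pf\check{\mathsf a}(x,P)e^{i\xi(P)}dP .
\]

\begin{corollary}\label{cor:Sn}
Fix $\Gamma$, $\varrho>0$ and $\mathsf a$. Let $\nu\to\infty$ in $i\af^*$, put $\hbar=1/\|\nu\|$, and suppose that $\hbar\nu\to i\xi$, where $\xi\in\af^*\subset\pf^*$ may be singular. Then
\[
\frac1{N(B_0(\nu,\varrho),\Gamma)}\sum_{\nu_j\in B_0(\nu,\varrho)}\Big|\langle\Op_\hbar(\mathsf a)\psi_j,\psi_j\rangle-\fint_X\mathsf a(x,\xi)\,dx\Big|^2\longrightarrow0 .
\]
\end{corollary}

Our bound applies equally to joint quasimodes of width $1/T$, and for these the exponent $r$ is sharp. Assume $T\ge C_0$, and partition the $N$ indices with $\nu_j\in B_0(\nu,1)$ into sets $J_1,\dots,J_n$. Let $E_l$ be the span of $\{\psi_j:j\in J_l\}$. Let $\mathcal V$ be the supremum of
\[
\frac1N\sum_{\phi\in\mathcal B}\Big|\langle a\phi,\phi\rangle-\fint_Ya\Big|^2
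\]
over all real $a$ on $Y$ with $|a|\le1$, and all unions $\mathcal B$ of orthonormal bases of the $E_l$.

\begin{theorem}\label{thm:sharp}
There are $c,C>0$, depending only on $G$ and $q$, such that
\[
\mathcal V\ge c\sum_l\Big(\frac{|J_l|}N\Big)^2-\frac CV .
\]
If the partition comes from cutting $B_0(\nu,1)$ into $O(T^r)$ cells of diameter at most $1/T$, and $V/T^r$ is large enough, then $\mathcal V\asymp T^{-r}$.
\end{theorem}

The last condition holds whenever $\nu$ is bounded and $V$ is large.

\begin{remark}
Three questions remain open. First, we do not know whether $T^{-r}$ is optimal for exact Maass forms. Taking the $E_l$ to be the joint eigenspaces in Theorem \ref{thm:sharp} shows that, for bounded $\nu$, a better bound valid for all bases would make the mean multiplicity $o(N/T^r)$. This is beyond what the trace formula gives. Second, for non-congruence lattices we do not prove that $\omega\gg\log V$. For simple $G$ an explicit but much slower rate of convergence is obtained in \cite{GMSY}. Third, we do not treat non-compact quotients.
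\end{remark}

\subsection{Comments on the proof}
As in \cite{BLL,LS,BM,BMMP}, we bound the variance by a Hilbert--Schmidt norm and estimate that norm using the spectral gap. We do not average a propagator over time. Instead we compress the observable between two smooth spectral projectors, as is done for graphs in \cite{BLS}. No volumes of intersections and no asymptotic expansions of spherical functions are then needed. The identity element of $\Gamma$ is handled by an $L^2$ restriction estimate, which produces the factor $T^{-r}$.

The difficulty lies in the other elements of $\Gamma$ when $\|\nu\|$ is much larger than $V$. They cannot be confined to a small thin part, and we have no symbol calculus, because $a$ is rough and $\nu$ may be singular. We split $a$ at the scale $\|\nu\|^{-1/4}$ and use two arguments.
\begin{itemize}
\item The rough part is negligible, because matrix coefficients of unitary representations of $G$ are H\"older continuous in the local $L^2$ sense, uniformly over all unit vectors (Lemma \ref{lem:holder}).
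\item For the smooth part we compare two spherical waves by slightly rotating one about the center of the other. This hardly changes the observable, but it makes the first wave oscillate (Lemma \ref{lem:rotate}).
\end{itemize}
We also need a lower bound of the correct order for the number of tempered forms in a ball of radius $\asymp1/T$, at an arbitrary point of $i\af^*$. This is Proposition \ref{prop:weyl}.

\section{Outline of proof and reduction steps}\label{sec:reduction}

From now on $c$ and $C$ denote positive constants which may change from line to line. They, and all implied constants, depend only on $G$, $q$ and $\varrho_0$. Let $\pi$ be the right regular representation on $L^2(X)$, and let $m(\nu,\delta)$ be the Plancherel measure of $B_0(\nu,\delta)$.

\subsection{The two main estimates}
The first estimate is proved in Section \ref{sec:weyl}, and the second in Sections \ref{sec:spectral} and \ref{sec:geom}.

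\begin{proposition}\label{prop:weyl}
If $C_0$ is large enough and $C_0/T\le\varrho\le\varrho_0$, then
\[
N(B_0(\nu,\varrho),\Gamma)\gg V\,m(\nu,\varrho).
\]
\end{proposition}

\begin{theorem}\label{thm:local}
Let $R\ge1$, $\nu\in i\af^*$ and $h\in G$. If $b\in L^\infty(X)$ has mean zero and $\|b\|_\infty\le1$, then
\[
\sum_{\nu_j,\nu_{j'}\in B_0(\nu,1/R)}|\langle b\,\pi(h)\psi_j,\psi_{j'}\rangle|^2\ll V\,m(\nu,1/R)\big(R^{-r}+e^{CR-cT}\big).
\]
\end{theorem}

\subsection{Deduction of Theorem \ref{thm:main}}
Put $b=a-\fint_X a$, and scale so that $\|b\|_\infty\le1$. Since $\langle\pi(h)\psi_j,\psi_j\rangle=\varphi_{\nu_j}(h)$, the summand in \eqref{eq:main} is $|\langle b\,\pi(h)\psi_j,\psi_j\rangle|^2$.

Take $R=\epsilon T$, where $\epsilon\le1/2$ is so small that $e^{CR-cT}\le e^{-cT/2}$ in Theorem \ref{thm:local}. If $C_0\ge\varrho_0/\epsilon$, then $R\ge1$ and $1/R\le\varrho$. Cover $B_0(\nu,\varrho)$ by $O((\varrho R)^r)$ balls of radius $1/2R$ with centers $\nu'\in B_0(\nu,\varrho)$. Replacing $\nu$ by $\nu'$ changes $T$ by $O(1)$, and $m(\nu',1/R)\ll(\varrho R)^{-r}m(\nu,\varrho)$ by \eqref{eq:m} below. We apply Theorem \ref{thm:local} to each ball $B_0(\nu',1/R)$, add the results, and use Proposition \ref{prop:weyl}. This gives
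\begin{equation}\label{eq:pairs}
\sum_{\substack{\nu_j,\nu_{j'}\in B_0(\nu,\varrho)\\ \dist(\nu_{j'},W\nu_j)\le1/T}}|\langle b\,\pi(h)\psi_j,\psi_{j'}\rangle|^2\ll V\,m(\nu,\varrho)\,T^{-r}\ll NT^{-r}.
\end{equation}
The terms with $j=j'$ yield \eqref{eq:main}.\qed

\subsection{Deduction of the corollaries}
Suppose that $G$ has property (T). By \cite[Theorem 1.5]{ABB}, pairwise non-conjugate irreducible lattices in $G$ give quotients converging to $S$ in the sense of Benjamini--Schramm. Hence $\omega(\Gamma)\to\infty$ as $V\to\infty$, and so $T\to\infty$ in Corollary \ref{cor:T}. For congruence subgroups of a fixed cocompact lattice, \cite[Theorem 1.12]{ABB} gives $\vol(Y_{\le L})\le e^{C_1L}V^{1-c_1}$ for $L>1$, with $c_1,C_1>0$ depending on that lattice. Thus $T\gg\log(2+V+\|\nu\|)$. This proves Corollary \ref{cor:T}.

For Corollary \ref{cor:Sn}, apply \eqref{eq:main} with $a=\check{\mathsf a}(\cdot,P)$ and $h=e^{\hbar P}$, and integrate over $P$ by Minkowski's inequality. With a mean square error $O_{\mathsf a}(T^{-r})$, we may replace $\langle\Op_\hbar(\mathsf a)\psi_j,\psi_j\rangle$ by
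\[
\int_\pf\varphi_{\nu_j}(e^{\hbar P})\fint_X\check{\mathsf a}(x,P)\,dx\,dP .
\]
The differential of the Iwasawa projection at the origin is the orthogonal projection $\pf\to\af$. Harish-Chandra's integral formula therefore shows that $\varphi_{\nu_j}(e^{\hbar P})\to\int_Ke^{i\xi(\Ad(u)P)}du$, uniformly over the window. Dominated convergence and the $K$-invariance of $\mathsf a$ finish the proof.\qed

\section{A Weyl type law in short windows}\label{sec:weyl}

\subsection{Notation}
Let $o=K\in S$, and use the metrics given by the Killing form. Haar measure on $K$ has mass one. For $g=(g_i)\in G$ put
\[
|g|=d(o,go),\qquad [g]=\min\big(1,\min_i|g_i|\big),\qquad B_L=\{g:|g|\le L\}.
\]
We have $\|\Ad g\|\le e^{C|g|}$ and $\vol(B_L)\ll e^{CL}$. Since $S$ is non-positively curved,
\begin{equation}\label{eq:expand}
d(e^Po,e^{P'}o)\ge\|P-P'\|\qquad(P,P'\in\pf).
\end{equation}

We use the spherical transform as in \cite[Ch.~IV]{He}. Let $\rho$ be the half-sum of the positive roots and $H_0$ the Iwasawa projection, so that $\varphi_\lambda(g)=\int_Ke^{(\lambda+\rho)(H_0(ug))}du$. For a bounded, compactly supported, bi-$K$-invariant function $k$ put
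\[
\hat k(\lambda)=\int_Gk\,\varphi_\lambda,\qquad k^*(g)=\overline{k(g^{-1})},\qquad k_x(g)=k(x^{-1}g).
\]
Then $\pi(k)\psi_j=\hat k(\nu_j)\psi_j$. With $\kappa=k*k^*=k^**k$ we have $\langle k_x,k_{x'}\rangle=\kappa(x^{-1}x')$, and Parseval's identity gives the pre-trace formula
\begin{equation}\label{eq:pretrace}
\sum_j|\hat k(\nu_j)|^2\psi_j(x)\overline{\psi_j(x')}=\sum_{\gamma\in\Gamma}\kappa(x^{-1}\gamma x').
\end{equation}
We normalize the Plancherel density $\beta$ so that
\begin{equation}\label{eq:inversion}
\kappa(g)=\int_{i\af^*}|\hat k(\lambda)|^2\,\overline{\varphi_\lambda(g)}\,\beta(\lambda)\,d\lambda .
\end{equation}
By the Paley--Wiener theorem, the transforms of the smooth $k$ supported in $B_L$ are exactly the $W$-invariant Laplace transforms $\int_\af\phi(H)e^{\lambda(H)}dH$ of smooth $\phi$ supported in $\|H\|\le L$.

Call $\lambda$ \emph{unitary} if $\varphi_\lambda$ is positive definite. Every $\nu_j$ is unitary. A unitary $\lambda$ has real part of norm at most $\|\rho\|$, and $-\bar\lambda\in W\lambda$. In particular, \emph{a unitary parameter with regular imaginary part is tempered}.

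Let $\pi_0$ be the restriction of $\pi$ to $L_0^2(X)$, and fix an integer $n>q/2$. Both $\pi_0$ and $\pi_0\otimes\bar\pi_0$ have a dense subspace with matrix coefficients in $L^{2n}(G)$. By \cite{CHH}, their matrix coefficients at $K$-fixed unit vectors are bounded by $\varphi_0^{1/n}$. So there is $\theta=\theta(G,q)>0$ such that
\begin{equation}\label{eq:gap}
|\langle\sigma(g)v,v\rangle|\ll e^{-\theta|g|}\|v\|^2\qquad(\sigma=\pi_0\text{ or }\pi_0\otimes\bar\pi_0,\ \ v\text{ fixed by }K).
\end{equation}

\subsection{Plancherel density and test functions}\label{sec:test}
Let $\alpha$ run over the indivisible positive roots. Put $d_\alpha=\dim\gf_\alpha+\dim\gf_{2\alpha}$ and $\beta_\alpha(t)=t^2(1+t)^{d_\alpha-2}$. The Gindikin--Karpelevich formula gives $\beta(\lambda)\asymp\prod_\alpha\beta_\alpha(|\langle\lambda,\alpha\rangle|)$. Each $\beta_\alpha$ is increasing, and $\beta_\alpha(ut)\le u^{d_\alpha+1}\beta_\alpha(t)$ for $u\ge1$.

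There is $c_0>0$ such that every $B_0(\nu,\delta)$ contains a ball $B_0(\nu',c_0\delta)$ on which
\begin{equation}\label{eq:subball}
|\langle\lambda,\alpha\rangle|\gg\delta+|\langle\nu,\alpha\rangle|\qquad\text{for all }\alpha.
\end{equation}
Indeed, if $\nu/i$ is dominant one can take $\nu'=\nu+i\delta\rho/2\|\rho\|$. It follows that
\begin{equation}\label{eq:m}
m(\nu,\delta)\asymp\delta^r\prod_\alpha\beta_\alpha\big(\delta+|\langle\nu,\alpha\rangle|\big).
\end{equation}

Fix a function $f$ on $\af_\C^*$ which is the Laplace transform of a smooth function supported in the unit ball of $\af$. We choose $f$ to be a product over the simple factors, non-negative on $i\af^*$, and at least $1$ on $B_0(0,1)$. For $R\ge1$ and $\nu\in i\af^*$ define $k=k_{\nu,R}$ by
\[
\hat k(\lambda)=\sum_{w\in W}f\big(R(w\lambda-\nu)\big).
\]
Then $k$ is supported in $B_R$ and is a product over the simple factors. On $i\af^*$ we have $0\le\hat k\ll1$, and $\hat k\ge1$ on $B_0(\nu,1/R)$. The rapid decay of $f$ and \eqref{eq:m} give
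\begin{equation}\label{eq:moments}
\int_{i\af^*}|\hat k|^2\,d\lambda\ll R^{-r},\qquad
\int_{i\af^*}|\hat k|^2\big(1+R\dist(\lambda,W\nu)\big)^2\beta\,d\lambda\asymp\|k\|_2^2\asymp m(\nu,1/R).
\end{equation}

\subsection{The trace formula}

\begin{lemma}\label{lem:decay}
For all unitary $\lambda$ and all $g\in G$ we have $|\varphi_\lambda(g)|\ll(1+\|\lambda\|[g])^{-1/4}$.
\end{lemma}

\begin{proof}
The function $\varphi_\lambda$ is a product over the simple factors of functions bounded by $1$, so we may assume that $G$ is simple. Blomer and Pohl \cite[Theorem 2]{BP} proved that
\[
|\varphi_\lambda(g)|\ll(1+\|\lambda\||g|)^{-1/2}\qquad(|g|\le2).
\]
It remains to treat $go=e^Po$ with $\|P\|\ge1$. The mean of $\Ad(u)P$ over $K$ is zero, so by \eqref{eq:expand} the connected set $Kgo$ contains a point at distance at least $1$ from $go$. For any $n$ we can thus choose $u_1,\dots,u_n\in K$ with $d(go,u_lgo)=l/n$. Then $|l-l'|/n\le|g^{-1}u_{l'}^{-1}u_lg|\le2$. Write $\varphi_\lambda(g)=\langle\sigma(g)v,v\rangle$, with $\sigma$ unitary and $v$ a $K$-fixed unit vector. We find
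\[
|\varphi_\lambda(g)|^2\le\Big\|\frac1n\sum_l\sigma(u_lg)v\Big\|^2\ll\frac1{n^2}\sum_{l,l'}\Big(1+\|\lambda\|\frac{|l-l'|}n\Big)^{-1/2}.
\]
As $n\to\infty$ the right side becomes $O((1+\|\lambda\|)^{-1/2})$.
\end{proof}

Let $k=k_{\nu,R}$, and let $k'$ be a test function with $|\hat k'|\le2|\hat k|$ on $i\af^*$. Since $1+\|\nu\|[g]\le(1+\|\lambda\|[g])(1+\dist(\lambda,W\nu))$, Lemma \ref{lem:decay} together with \eqref{eq:inversion} and \eqref{eq:moments} gives
\begin{equation}\label{eq:kernel}
|k'*k'^*(g)|\ll\|k\|_2^2\,(1+\|\nu\|[g])^{-1/4}.
\end{equation}
The next lemma contains all we need about $\Gamma$ apart from \eqref{eq:gap}. It is proved in Appendix \ref{app}. We abbreviate $\omega=\omega(\Gamma)$.

\begin{lemma}\label{lem:count}
For all $L,M\ge1$ we have
\begin{enumerate}[label={\rm(\roman*)}]
\item $n_L:=\sup_{x\in G}\#\{\gamma\in\Gamma:|x^{-1}\gamma x|\le L\}\ll e^{CL}(1+\omega)^C$;
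\item $\displaystyle\fint_X\ \sum_{\gamma\ne1,\ |x^{-1}\gamma x|\le L}\big(1+M[x^{-1}\gamma x]\big)^{-1/8}dx\ll e^{CL-c\omega}M^{-c}$;
\item $V\gg e^{c\omega}$.
\end{enumerate}
\end{lemma}

Suppose that $k'$ is as above and is supported in $B_{2R}$. Integrate \eqref{eq:pretrace} over the diagonal, and apply \eqref{eq:kernel} and Lemma \ref{lem:count}(ii) with $M=1+\|\nu\|$. We obtain
\begin{equation}\label{eq:trace}
\sum_j|\hat k'(\nu_j)|^2=V\|k'\|_2^2+O\big(V\|k\|_2^2\,e^{CR-cT}\big).
\end{equation}

\subsection{Proof of Proposition \ref{prop:weyl}}
Non-tempered parameters can carry exponentially large weights in \eqref{eq:trace}. We remove them, together with the distant tempered ones, by Chebyshev's inequality. For $H\in\af$ put $E_H(\lambda)=|W|^{-1}\sum_we^{w\lambda(H)}$.

\begin{lemma}\label{lem:separate}
If $\nu\in i\af^*$ and $\lambda\in\af_\C^*$ satisfy $\dist(\lambda,W\nu)\ge\delta$, then
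\[
\fint_{\|H\|\le1/\delta}|E_H(\lambda)-E_H(\nu)|^2\,dH\gg1 .
\]
\end{lemma}

\begin{proof}
By scaling, assume $\delta=1$. For each $w\in W$ choose a complex linear form $l_w$ of norm at most $1$ with $l_w(w\lambda-\nu)=1$. Put $p=\prod_w(1-l_w)$, and define $F$ by
\[
F(\nu+z)=f(z)\,p(z)\,\overline{p(-\bar z)}.
\]
Then $F$ is the Laplace transform of a function $\phi$ supported in the unit ball, with $\|\phi\|_2\ll1$. Moreover $F$ vanishes on $W\lambda$, is non-negative on $i\af^*$, and satisfies $F(\nu)\ge1$. Hence $\int\phi(H)(E_H(\nu)-E_H(\lambda))\,dH\ge1/|W|$. Now apply Cauchy--Schwarz.
\end{proof}

In proving the proposition we may assume $\varrho\le1$. Put $\delta=c_0\varrho$, and choose a ball $B_0(\nu',\delta)\subset B_0(\nu,\varrho)$ as in \eqref{eq:subball}. It meets no wall. Let $R=\Lambda/\delta$, where $\Lambda\ge1$ is a constant to be chosen, and let $k=k_{\nu',R}$.

For $\|H\|\le1/\delta$ define $k_H$ by $\hat k_H=\hat k\cdot(E_H-E_H(\nu'))$. This function is supported in $B_{2R}$. On $i\af^*$ we have
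\[
|E_H(\lambda)-E_H(\nu')|\le\min\big(2,\ \Lambda^{-1}R\dist(\lambda,W\nu')\big),
\]
so $\|k_H\|_2^2\ll\Lambda^{-2}\|k\|_2^2$ by \eqref{eq:moments}. Apply \eqref{eq:trace} to $k_H$, average over $H$, and use Lemma \ref{lem:separate}. The result is
\[
\sum_{\dist(\nu_j,W\nu')\ge\delta}|\hat k(\nu_j)|^2\ll V\|k\|_2^2\big(\Lambda^{-2}+e^{CR-cT}\big).
\]
Choose $\Lambda$ large, and then $C_0$ large. This makes $T$ large and $R/T$ small. Comparing with \eqref{eq:trace} for $k$ itself, we get
\[
\sum_{\dist(\nu_j,W\nu')<\delta}|\hat k(\nu_j)|^2\ge\tfrac12V\|k\|_2^2\gg V\,m(\nu,\varrho).
\]
The parameters in this sum have regular imaginary part. They are therefore tempered, lie in $B_0(\nu,\varrho)$, and contribute $O(1)$ each.\qed

\section{Spectral side}\label{sec:spectral}

Fix $\nu$, $R\ge1$ and $h\in G$, and put $k=k_{\nu,R}$ and $\kappa=k*k^*$. For $b\in L^2(X)$ write $c_b(z)=\langle b,\pi(z)b\rangle$. In this section we estimate
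\begin{equation}\label{eq:M}
\cM(b)=\int_G\overline{\kappa(z)}\,\kappa(h^{-1}zh)\,c_b(z)\,dz .
\end{equation}
We shall see in \S\ref{sec:kernel} that this is the contribution of $\gamma=1$ to our Hilbert--Schmidt norm.

\subsection{A restriction estimate}
The next lemma is a spherical case of the restriction estimates studied by Anker \cite{An} and Kaizuka \cite{Ka}. We include a proof because we need it at all scales.

\begin{lemma}\label{lem:restriction}
For all $L>0$ and all regular $\lambda\in i\af^*$ we have $\int_{B_L}|\varphi_\lambda|^2\ll L^r/\beta(\lambda)$.
\end{lemma}

\begin{proof}
By duality it suffices to show that $|\hat\phi(\lambda)|^2\ll L^r\|\phi\|_2^2/\beta(\lambda)$ for smooth bi-$K$-invariant $\phi$ supported in $B_L$. Fix an integer $n>\max d_\alpha$, and put
\[
F(z)=\hat\phi(z)\,f(L(z-\lambda))\prod_\alpha\langle z,\alpha\rangle^n,\qquad t_\alpha=L^{-1}+|\langle\lambda,\alpha\rangle| .
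\]
The function $t^{2n}/\beta_\alpha(t)$ is increasing, and grows by a factor at most $u^{2n}$ when $t$ is multiplied by $u\ge1$. Also $|\langle z,\alpha\rangle|\ll t_\alpha(1+L\|z-\lambda\|)$. The rapid decay of $f$ and the spherical Plancherel formula therefore give
\[
\int_{i\af^*}|F(z)|^2dz\ll\|\phi\|_2^2\prod_\alpha\frac{t_\alpha^{2n}}{\beta_\alpha(t_\alpha)} .
\]
Now $F$ is the Laplace transform of a function supported in $\|H\|\le2L$. By Cauchy--Schwarz and the Euclidean Plancherel formula,
\[
|F(\lambda+\zeta\rho)|^2\ll L^r\int_{i\af^*}|F|^2\qquad(\zeta\in\C,\ |\zeta|=1/L).
\]
The mean of $\log|\langle\lambda+\zeta\rho,\alpha\rangle|$ over this circle is $\log\max(|\langle\lambda,\alpha\rangle|,\langle\rho,\alpha\rangle/L)=\log t_\alpha+O(1)$. Since $\log|\hat\phi(\lambda+\zeta\rho)f(L\zeta\rho)|$ is subharmonic in $\zeta$, it follows that
\[
|\hat\phi(\lambda)|\prod_\alpha t_\alpha^n\ll\max_{|\zeta|=1/L}|F(\lambda+\zeta\rho)| .
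\]
These bounds combine to give $|\hat\phi(\lambda)|^2\ll L^r\|\phi\|_2^2/\prod_\alpha\beta_\alpha(t_\alpha)$, which suffices.
\end{proof}

By \eqref{eq:inversion}, Minkowski's inequality, Cauchy--Schwarz and \eqref{eq:moments}, we deduce that
\begin{equation}\label{eq:nonconc}
\int_{B_L}|\kappa|^2\ll L^r\Big(\int_{i\af^*}|\hat k|^2\beta^{1/2}\,d\lambda\Big)^2\ll(L/R)^r\|k\|_2^2\qquad(L>0).
\end{equation}
We also have $\|\kappa\|_2\ll\|k\|_2$. Both bounds hold for each simple factor separately, so $\int_{|z_i|\le t}|\kappa|^2\ll t\|k\|_2^2$ for $t\le1$. Summing over shells gives
\begin{equation}\label{eq:weights}
\int_G|\kappa(z)|^2e^{-\theta|z|/2}dz\ll R^{-r}\|k\|_2^2,\qquad\int_G|\kappa(z)|^2[z]^{-1/4}dz\ll\|k\|_2^2 .
\end{equation}

\subsection{The main term}
Put
\[
\Phi_b(z)=\int_K\int_K|c_b(uzu')|^2\,du\,du'.
\]
This is the matrix coefficient of a $K$-fixed vector in $\pi\otimes\bar\pi$, namely the average over $K$ of $b\otimes\bar b$. In particular $\Phi_b$ is positive definite.

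\begin{proposition}\label{prop:mainterm}
If $b\in L^2_0(X)$, then $|\cM(b)|\ll R^{-r}\|k\|_2^2\|b\|_2^2$.
\end{proposition}

\begin{proof}
By \eqref{eq:gap} we have $\Phi_b(z)\ll e^{-\theta|z|}\|b\|_2^4$. Since $\kappa$ is bi-$K$-invariant, \eqref{eq:weights} gives
\[
\int_G|\kappa|^2|c_b|\le\int_G|\kappa|^2\Phi_b^{1/2}\ll R^{-r}\|k\|_2^2\|b\|_2^2 .
\]
The integral $\int_G|\kappa(h^{-1}zh)|^2|c_b(z)|\,dz$ obeys the same bound, because $c_b(hzh^{-1})=c_{\pi(h)^{-1}b}(z)$. Apply Cauchy--Schwarz to \eqref{eq:M}.
\end{proof}

\begin{remark}
For $h=1$ the spectral gap is used nowhere else. If it is assumed only for the action of one factor $G_1$, of rank $r_1$, then $\Phi_b(z)\ll e^{-\theta|z_1|}\|b\|_2^4$. Applying \eqref{eq:nonconc} to $G_1$ then gives Theorem \ref{thm:main} for $h=1$, with $T^{-r_1}$ in place of $T^{-r}$. This is the hypothesis made in \cite{BMMP}.
\end{remark}

\subsection{The rough part of the observable}
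The following lemma rests on the orthogonality relations for the $ax+b$ group; see \cite{DM}.

\begin{lemma}\label{lem:holder}
Let $\sigma$ be a unitary representation of $G$ on a separable Hilbert space. For all vectors $v,w$ and all $Z\in\gf$ in a fixed small neighborhood of $0$,
\[
\int_{B_1}|\langle\sigma(g)(\sigma(e^Z)v-v),w\rangle|^2\,dg\ll\|Z\|\,\|v\|^2\|w\|^2 .
\]
\end{lemma}

\begin{proof}
The conjugates of root vectors span $\gf$. So $\gf$ has a basis $E_1,\dots,E_n$ with $[H_l,E_l]=E_l$ for suitable $H_l\in\gf$. Write $e^Z=e^{s_1E_1}\cdots e^{s_nE_n}$ with $s_l\ll\|Z\|$. By telescoping, it suffices to treat $Z=sE$, where $(H,E)$ is one of these pairs. Put $v'=\sigma(e^{sE})v-v$.

Restrict $\sigma$ to the group $\{e^{tH}e^{yE}\}$. The vector $v'$ is orthogonal to the vectors fixed by $e^{\R E}$. By the imprimitivity theorem, the orthocomplement of those vectors is a space of vector-valued functions on $\R^\times$, square integrable for $d\xi/|\xi|$. On it $e^{yE}$ acts as multiplication by $e^{iy\xi}$, and $e^{tH}$ acts by the substitution $\xi\mapsto e^t\xi$. Plancherel's formula in $y$ gives
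\begin{align*}
\iint_{\R^2}|\langle\sigma(e^{tH}e^{yE})v',w\rangle|^2\,dy\,dt&=2\pi\iint|\langle v'(\xi),w(e^{-t}\xi)\rangle|^2\,dt\,\frac{d\xi}{\xi^2}\\
&\le2\pi\|w\|^2\int\frac{|e^{is\xi}-1|^2}{|\xi|}\|v(\xi)\|^2\frac{d\xi}{|\xi|}\le4\pi|s|\,\|v\|^2\|w\|^2 .
\end{align*}
In the integral over $B_1$, substitute $ge^{tH}e^{yE}$ for $g$ and average over $0\le t,y\le1$. The new variable $g$ stays in a fixed compact set. For each such $g$, apply the last bound with $\sigma(g)^{-1}w$ in place of $w$.
\end{proof}

For small $s>0$ choose a smooth probability density $\chi_s$ on $G$, supported in $\{e^Z:\|Z\|\le s\}$, whose first derivatives have $L^1$ norm $O(1/s)$. Put $b_s=\pi(\chi_s)b$. If $b$ has mean zero and $\|b\|_\infty\le1$, then the same is true of $b_s$, and
\begin{equation}\label{eq:lip}
|b_s(xe^Z)-b_s(x)|\ll\|Z\|/s\qquad(x\in X,\ Z\in\gf).
\end{equation}

\begin{proposition}\label{prop:rough}
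For all $b\in L^2(X)$ we have $|\cM(b-b_s)|\ll s^c\|k\|_2^2\|b\|_2^2$.
\end{proposition}

\begin{proof}
Assume $\|b\|_2=1$, and put $\Phi=\Phi_{b-b_s}$. Lemma \ref{lem:holder} and Minkowski's inequality give
\[
\int_{B_1}\Phi=\int_{B_1}|c_{b-b_s}|^2\ll s .
\]
By the Bochner--Godement theorem, $\Phi=\int\varphi_\lambda\,d\mu(\lambda)$ for a positive measure $\mu$ on the unitary parameters. Its mass is $\Phi(1)\ll1$.

Let $L\ge1$, and let $\chi$ be the uniform probability density on $B_{c/L}$. Since $\|H_0(g)\|\le|g|$, a small enough $c$ ensures that $|\hat\chi(\lambda)|\ge1/2$ for $\|\lambda\|\le L$. The function $\chi*\chi^*$ is supported in $B_1$ and is $O(L^{\dim S})$. Hence
\[
\mu\{\|\lambda\|\le L\}\le4\int|\hat\chi|^2d\mu=4\int_G(\chi*\chi^*)\,\Phi\ll L^{\dim S}s .
\]
For $\|\lambda\|>L$ we use Lemma \ref{lem:decay}. Choosing $L=s^{-1/(1+\dim S)}$, we find
\[
\Phi(z)\ll L^{\dim S}s+(L[z])^{-1/4}\ll s^c[z]^{-1/4}.
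\]
Finally $|\cM(b-b_s)|^2\le\|\kappa\|_2^2\int_G|\kappa|^2\Phi$ by Cauchy--Schwarz, and \eqref{eq:weights} completes the proof.
\end{proof}

\section{Geometric side}\label{sec:geom}

We now prove Theorem \ref{thm:local}, keeping the notation of Section \ref{sec:spectral}. Until \S\ref{sec:largeh} we assume that $|h|\le R$.

\subsection{The kernel}\label{sec:kernel}
For $b\in L^\infty(X)$ put
\[
\mathbf A_b=\pi(k)\,b\,\pi(h)\,\pi(k).
\]
We have $\langle\mathbf A_b\psi_j,\psi_{j'}\rangle=\hat k(\nu_j)\hat k(\nu_{j'})\langle b\,\pi(h)\psi_j,\psi_{j'}\rangle$. Thus the sum in Theorem \ref{thm:local} is at most $\|\mathbf A_b\|_\HS^2$.

Regard $b$ as a function on $G$. The kernel of $\mathbf A_b$ is $\sum_\gamma A_x(\gamma y)$, where
\[
A_x=Q(b\,k_x),\qquad Q\phi=\int_G\phi(g)\,k_{gh}\,dg .
\]
The operator $Q$ is a right translation followed by right convolution with $k$. So it commutes with left translations, and its norm on $L^2(G)$ is at most $\sup_{i\af^*}|\hat k|\ll1$. The function $A_x$ is supported in $xB_{3R}$, and $A_{\gamma x}(\gamma y)=A_x(y)$. Unfolding, we get
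\begin{equation}\label{eq:unfold}
\|\mathbf A_b\|_\HS^2=\int_X\ \sum_{|x^{-1}\gamma x|\le6R}\langle A_x,A_{\gamma x}\rangle\,dx .
\end{equation}

The term $\gamma=1$ is $\cM(b)$. To see this, write
\[
\|A_x\|_2^2=\int_G\int_Gk(v)\overline{k(vz)}\,b(xv)\overline{b(xvz)}\,\kappa(h^{-1}zh)\,dv\,dz,
\]
and integrate first over $x\in X$ and then over $v$. Since $\|A_{\gamma x}\|_2=\|A_x\|_2$, we also obtain the crude bound
\begin{equation}\label{eq:crude}
\|\mathbf A_b\|_\HS^2\le n_{6R}\,\cM(b).
\end{equation}

\subsection{Rotating a spherical wave}

\begin{lemma}\label{lem:rotate}
Suppose that $\|\nu\|$ exceeds a large constant, and put $s=\|\nu\|^{-1/4}$. Let $\|b\|_\infty\le1$, and form $A_x$ with $b_s$ in place of $b$. Then for $|x^{-1}x'|\le6R$,
\[
|\langle A_x,A_{x'}\rangle|\ll e^{CR}\|k\|_2^2\big(1+\|\nu\|^{1/2}[x^{-1}x']\big)^{-1/8}.
\]
\end{lemma}

\begin{proof}
Write $x'^{-1}xo=e^Po$ with $P=\sum P_i\in\pf$. No non-zero vector of $\pf_i$ commutes with $\kf_i$. So there are unit vectors $Z_i\in\kf_i$ whose brackets with $P_i$ have norm $\gg\|P_i\|$. Put $Z=\sum Z_i$, and consider the rotations
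\[
u_\tau=x'e^{\tau Z}x'^{-1},\qquad0\le\tau\le\tau_0=\|\nu\|^{-1/2}.
\]
Applying \eqref{eq:expand} in each factor, we find
\[
[(u_\tau x)^{-1}u_{\tau'}x]\gg|\tau-\tau'|\,[x^{-1}x'] .
\]
Hence \eqref{eq:kernel} gives
\begin{equation}\label{eq:avg}
\Big\|\fint_0^{\tau_0}k_{u_\tau x}\,d\tau\Big\|_2^2=\fint_0^{\tau_0}\!\fint_0^{\tau_0}\kappa\big((u_\tau x)^{-1}u_{\tau'}x\big)\,d\tau\,d\tau'\ll\|k\|_2^2\big(1+\|\nu\|\tau_0[x^{-1}x']\big)^{-1/4}.
\end{equation}

Left translation by $u_\tau$ is unitary and commutes with $Q$. It fixes $k_{x'}$, sends $k_x$ to $k_{u_\tau x}$, and sends $b_s$ to the function
\[
g\longmapsto b_s(u_\tau^{-1}g)=b_s\big(g\exp(-\tau\Ad(g^{-1}x')Z)\big).
\]
On the supports of $k_{x'}$ and $k_{u_\tau x}$ we have $|g^{-1}x'|\le7R$. There, by \eqref{eq:lip}, this function differs from $b_s$ by $O(e^{CR}\tau_0/s)$. Therefore
\[
\langle A_x,A_{x'}\rangle=\langle Q(b_sk_{u_\tau x}),Q(b_sk_{x'})\rangle+O\big(e^{CR}\|\nu\|^{-1/4}\|k\|_2^2\big).
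\]
Average over $\tau$, and apply Cauchy--Schwarz and \eqref{eq:avg}. The error term is acceptable because $[x^{-1}x']\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local} for $|h|\le R$}
Since $\|k\|_2^2\asymp m(\nu,1/R)$, it suffices to prove that
\begin{equation}\label{eq:goal}
\|\mathbf A_b\|_\HS^2\ll V\|k\|_2^2\big(R^{-r}+e^{CR-cT}\big).
\end{equation}

Suppose first that $\omega\ge T/2$, or that $\|\nu\|$ is too small for Lemma \ref{lem:rotate}. Then $T\le2\omega+O(1)$. In \eqref{eq:unfold} we bound the term $\gamma=1$ by Proposition \ref{prop:mainterm}. For the other terms we use the trivial bound $|\langle A_x,A_{\gamma x}\rangle|\ll\|k\|_2^2$ and Lemma \ref{lem:count}(ii) with $M=1$. This gives \eqref{eq:goal}.

Otherwise $\|\nu\|\gg e^{T/2}$. Put $s=\|\nu\|^{-1/4}$ and write $\mathbf A_b=\mathbf A_{b_s}+\mathbf A_{b-b_s}$. The operator $\mathbf A_{b_s}$ satisfies \eqref{eq:goal}, by \eqref{eq:unfold}, Proposition \ref{prop:mainterm}, Lemma \ref{lem:rotate}, and Lemma \ref{lem:count}(ii) with $M=\|\nu\|^{1/2}$. For the rough part, \eqref{eq:crude}, Lemma \ref{lem:count}(i) and Proposition \ref{prop:rough} give
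\[
\|\mathbf A_{b-b_s}\|_\HS^2\ll e^{CR}(1+T)^Cs^c\,V\|k\|_2^2\ll e^{CR-cT}V\|k\|_2^2 .
\]
This proves \eqref{eq:goal} in the second case too.\qed

\subsection{Proof of Theorem \ref{thm:local} for $|h|>R$}\label{sec:largeh}
Here only the bound $|b|\le1$ is needed. Put $k_0=k_{\nu,1}$ and $\kappa_0=k_0*k_0^*$. For $\phi\ge0$ on $G$ define
\[
I(\phi)=\int_X\int_K\int_K\sum_{\gamma\in\Gamma}\phi\big((xuh)^{-1}\gamma\,xu'h\big)\,du\,du'\,dx .
\]
For each $j$ we have
\[
\sum_{j'}|\langle b\,\pi(h)\psi_j,\psi_{j'}\rangle|^2=\int_X\Big|\int_Kb(xu)\psi_j(xuh)\,du\Big|^2dx .
\]
Multiply by $|\hat k_0(\nu_j)|^2$, sum over $j$, and use \eqref{eq:pretrace}. This shows that the sum in Theorem \ref{thm:local} is at most $I(|\kappa_0|)$.

For a factor $G_i$ and $0<t\le2$, let $\Omega=\Omega_{i,t}$ be the set of $g$ with $|g_i|\le t$ and $|g_l|\le2$ for all $l$. Put $\chi=\vol(\Omega)^{-1/2}\mathbf 1_{\Omega\cdot\Omega}$. Then $\chi*\chi^*$ is at least $1$ on $\Omega$, is $O(1)$, and is supported in a fixed ball. By \eqref{eq:pretrace} and Lemma \ref{lem:count}(ii) we have $\sum_j|\hat\chi(\nu_j)|^2\ll V$. Moreover $(\int\chi)^2\ll\vol(\Omega)\ll t$. Separating the constant eigenfunction and using \eqref{eq:gap} for the others, we get
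\[
I(\mathbf 1_\Omega)\le I(\chi*\chi^*)=\sum_j|\hat\chi(\nu_j)|^2|\varphi_{\nu_j}(h)|^2\ll t+e^{-2\theta R}V .
\]

Now take $t=(1+\|\nu\|)^{-1/2}$. By \eqref{eq:kernel},
\[
|\kappa_0|\ll\|k_0\|_2^2\Big(\sum_i\mathbf 1_{\Omega_{i,t}}+t^{1/4}\mathbf 1_{\Omega_{1,2}}\Big),
\]
and so $I(|\kappa_0|)\ll\|k_0\|_2^2(t^{1/4}+e^{-2\theta R}V)$. Lemma \ref{lem:count}(iii) gives $t^{1/4}\ll Ve^{-cT}$, and \eqref{eq:m} gives $\|k_0\|_2^2\ll R^Cm(\nu,1/R)$. The theorem follows.\qed

\section{Optimality for quasimodes}

We prove Theorem \ref{thm:sharp} by choosing the observable at random. Let $\Pi_l(x,y)$ be the kernel of the orthogonal projection $\Pi_l$ onto $E_l$, and let $k_0=k_{\nu,1}$. The kernel of $\pi(k_0)$ on $Y\times Y$ is supported where $d(x,y)\le1$. By \eqref{eq:trace} and Proposition \ref{prop:weyl} we have $\|\pi(k_0)\|_\HS^2\ll Vm(\nu,1)\ll N$. Since $|J_l|\le\operatorname{tr}(\Pi_l\,\pi(k_0))$, Cauchy--Schwarz gives
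\begin{equation}\label{eq:neardiag}
\iint_{d(x,y)\le1}|\Pi_l(x,y)|^2\,dx\,dy\gg|J_l|^2/N .
\end{equation}

Take a maximal $1$-separated subset of $Y$, and let $U_1,U_2,\dots$ be the closed balls of radius $2$ about its points. Lifting to $S$ shows that these balls have bounded volume and bounded overlap. Any two points at distance at most $1$ lie in a common ball. Put $a=\sum_p\pm\mathbf 1_{U_p}$, with independent uniform signs, and let $\bar a=\fint_Ya$. Then $\|a\|_\infty\ll1$ and $\mathbb E\,\bar a^2\ll1/V$. The covariance $\mathbb E\,a(x)a(y)$ is non-negative, and it is at least $1$ when $d(x,y)\le1$. Thus $\mathbb E\|\Pi_la\Pi_l\|_\HS^2$ is at least the left side of \eqref{eq:neardiag}, and
\[
\mathbb E\sum_l\|\Pi_l(a-\bar a)\Pi_l\|_\HS^2\ge\sum_l\Big(\tfrac12\,\mathbb E\|\Pi_la\Pi_l\|_\HS^2-|J_l|\,\mathbb E\,\bar a^2\Big)\ge\frac cN\sum_l|J_l|^2-\frac{CN}V .
\]
Fix signs for which the sum is at least its mean, rescale $a$, and choose in each $E_l$ an orthonormal basis diagonalizing $\Pi_la\Pi_l$. This proves the first assertion.

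If there are $O(T^r)$ cells, then $\sum_l|J_l|^2\gg N^2T^{-r}$, which gives $\mathcal V\gg T^{-r}$ once $V/T^r$ is large. Conversely, $N\mathcal V$ is at most the supremum over $a$ of $\sum_l\|\Pi_l(a-\bar a)\Pi_l\|_\HS^2$. For cells of diameter at most $1/T$ this is $O(NT^{-r})$, by \eqref{eq:pairs}.\qed

\appendix
\section{Short lattice elements}\label{app}

Here we prove Lemma \ref{lem:count}. Arithmeticity will take the place of uniform discreteness. The definition of $\omega$ implies that
\begin{equation}\label{eq:thin}
\vol(Y_{\le L})\le e^{L-\omega}V\qquad(L\ge0).
\end{equation}

\subsection{Distance to the identity}
By the arithmeticity theorem \cite[Ch.~IX]{Ma}, $\Gamma$ is an arithmetic subgroup of $\mathbf H(F)$. Here $F$ is the trace field, $\mathbf H$ is an absolutely simple adjoint $F$-group, and $\mathbf H(F\otimes\R)^\circ$ is the product of $G$ with a compact group. Put $D=[F:\Q]$. Fr\k{a}czyk, Hurtado and Raimbault (\cite[Theorem D]{FHR1}, restated as \cite[Theorem D]{FHR2}) proved that $\vol(Y_{\le c_1D})\le e^{-c_2D}V$, with $c_1,c_2>0$ depending only on $G$. Hence
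\begin{equation}\label{eq:degree}
D\ll1+\omega .
\end{equation}

Let $1\ne\gamma\in\Gamma$ and $x\in G$. Each component $\gamma_i$ is non-trivial, and it is semisimple because $\Gamma$ is cocompact. So $\Ad\gamma_i$ has an eigenvalue $z\ne1$. Consider the characteristic polynomial of $\gamma$ on the Lie algebra of $\mathbf H$, viewed as a vector space over $\Q$. It has integer coefficients and degree $O(D)$, and $z$ is a root. Its roots off the unit circle are eigenvalues of $\Ad\gamma$ on $\gf$. Thus the Mahler measure of $z$ satisfies
\[
\log\mathsf M(z)\ll\log\|\Ad(x^{-1}\gamma x)\| .
\]
If $z$ is not a root of unity, Dobrowolski's theorem \cite{Do} gives $\log\mathsf M(z)\gg(\log2D)^{-3}$. If it is one, then its order is $O(D^2)$, so $|z-1|\gg D^{-2}$. In both cases
\begin{equation}\label{eq:discrete}
\|\Ad(x^{-1}\gamma x)-1\|\gg D^{-2}.
\end{equation}
Next, the norm of $z-1$ is a non-zero integer, so $1\le|z-1|\,2^{\deg z}\,\mathsf M(z)$. Consequently, if $|x^{-1}\gamma x|\le L$, then
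\begin{equation}\label{eq:liouville}
\|\Ad(y^{-1}\gamma_iy)-1\|\ge|z-1|\ge e^{-C(L+D)}\qquad\text{for all }y\in G_i .
\end{equation}

\subsection{Almost fixed points}

\begin{lemma}\label{lem:slab}
Let $g\in G_i$, and suppose that $\|\Ad g'-1\|\ge\eta$ for every conjugate $g'$ of $g$, where $0<\eta\le1$. Then
\[
\vol\{y\in G_i:|y|\le1,\ |y^{-1}gy|\le t\}\ll t/\eta .
\]
\end{lemma}

\begin{proof}
We may assume that $t/\eta$ is small and that the set is non-empty. After conjugating $g$ by one of its elements, we may assume that $|g|\le t$, at the cost of allowing $|y|\le2$. Write $g=e^{P_0}u$ with $\|P_0\|\le t$ and $u\in K_i$. Then $\|\Ad u-1\|\ge\eta/2$. Since $\kf_i=[\pf_i,\pf_i]$, the restriction of $\Ad u-1$ to $\pf_i$ has norm $\gg\eta$. If $y$ belongs to the set and $yo=e^Po$, then \eqref{eq:expand} gives
\[
\|\Ad(u)P-P\|\le d(uyo,gyo)+d(gyo,yo)\ll t .
\]
So $P$ lies in a slab of width $O(t/\eta)$, and $\|P\|\le2$.
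\end{proof}

\subsection{Proof of Lemma \ref{lem:count}}
Let $U=\{e^Z:\|Z\|\le cD^{-2}\}$. By \eqref{eq:discrete} the sets $x^{-1}\gamma x\,U$, $\gamma\in\Gamma$, are disjoint. Those with $|x^{-1}\gamma x|\le L$ lie in $B_{L+1}$. Comparing volumes and using \eqref{eq:degree} gives (i). The same disjointness shows that $V\gg1$ when $\omega\le2$. When $\omega>2$, \eqref{eq:thin} shows that a ball of radius $\omega/2$ embeds in $Y$. This proves (iii).

Let $\mathcal E$ be the left side of (ii). The integrand is at most $n_L$ and vanishes off $Y_{\le L}$. By (i) and \eqref{eq:thin},
\begin{equation}\label{eq:E1}
\mathcal E\ll e^{CL-\omega/2}.
\end{equation}
This settles the case $M=1$. For $M>1$ put $t=M^{-1/2}$. The terms with $[x^{-1}\gamma x]>t$ contribute at most $n_LM^{-1/16}$. Each remaining term has $|(x^{-1}\gamma x)_i|\le t$ for some $i$. For a given $i$, replace $x$ by $xy$ and average over $y\in G_i$ with $|y|\le1$. For fixed $x$ at most $n_{L+2}$ elements $\gamma$ occur. By \eqref{eq:liouville} and Lemma \ref{lem:slab}, each occurs for a set of $y$ of measure $O(te^{C(L+D)})$. In view of \eqref{eq:degree} we obtain
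\begin{equation}\label{eq:E2}
\mathcal E\ll e^{CL+C\omega}M^{-1/16}.
\end{equation}
A geometric mean of \eqref{eq:E1} and \eqref{eq:E2}, with small weight on the second, gives (ii).\qed

\end{document}
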